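\documentclass{article}
\usepackage{amssymb,amsmath,latexsym}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\OO{\mathcal{O}}
\def\m{\mathfrak{m}}
\def\q{\mathfrak{q}}
\newcommand\tr{\operatorname{tr}}
\newcommand\ord{\operatorname{ord}}
\newcommand\im{\operatorname{Im}}

\begin{document}
\setlength{\parindent}{0pt}
\setlength{\parskip}{0.4cm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\begin{center}
{\Large\bf Lefschetz numbers and Zariski's multiplicity question}%
\footnote{\emph{Keywords}: multiplicity, embedded topological type, monodromy, Lefschetz number, polar curve. \\
\emph{2020 Mathematics Subject Classification.} \emph{Primary} 32S50; \emph{Secondary} 14B05, 32S40, 32S55.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\footnotesize
{\it Abstract:} For a holomorphic germ of multiplicity $\nu$ in $n$ variables, let $\Lambda_m$ be the
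Lefschetz number of the $m$-th iterate of the monodromy. We prove the sharp inequality
  \[ |1-\Lambda_m| \leq (\nu-1)(m-1)^{n-1} \qquad (m \geq 2) \ , \]
which bounds the multiplicity from below by topological data. It follows that, in every dimension, a
hypersurface with the embedded topological type of an {\bf ordinary $d$-fold point} is itself an ordinary
$d$-fold point. More generally, Zariski's multiplicity question has a positive answer as soon as one of the two
germs has a projective tangent cone of degree $d$ with isolated singularities of total Milnor number less than
$(d-1)^{n-1}/d$. Nothing is assumed about the other germ.
\normalsize


\section{Introduction}
In 1971, Zariski \cite{zariski} asked whether the multiplicity of a complex hypersurface can be read off from its
topology. Let $\m$ be the maximal ideal in the ring of holomorphic germs at $0 \in \C^n$. For a nonzero
$f \in \m$, write
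  \[ f = f_{\nu} + f_{\nu+1} + \cdots \ , \qquad f_{\nu} \neq 0 \ , \]
with $f_j$ homogeneous of degree $j$. Then $\nu = \nu(f)$ is the {\bf multiplicity} of $f$, and
$\{ f_\nu = 0 \} \subset \P^{n-1}$ is its {\bf projective tangent cone}. Two reduced germs $f, g$ are
{\bf topologically equivalent} if a germ of homeomorphism of $(\C^n,0)$ carries $f^{-1}(0)$ to $g^{-1}(0)$.
Zariski's question is whether this forces $\nu(f) = \nu(g)$.

The answer is positive for plane curves, for surfaces of multiplicity two \cite{navarro}, for isolated
quasihomogeneous surface singularities \cite{xuyau}, and within families of isolated singularities
\cite{bobadilla}. For isolated singularities it is also positive if one asks for a contactomorphism of the
embedded links \cite{mclean}. Further cases can be found in \cite{eyral,sampaio}. On the other hand, two recent
preprints \cite{openai1,openai2} announce counterexamples, one of them in $\C^4$. So one should ask
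{\it which} germs have the following property.
\begin{definition} A reduced germ $f$ is {\bf multiplicity-rigid} if $\nu(g) = \nu(f)$ for every reduced germ
$g$ which is topologically equivalent to $f$.
\end{definition}
The first case to consider is that of an {\bf ordinary $d$-fold point}, also called a semihomogeneous germ:
$\nu(f) = d \geq 2$, and the form $f_d$ has no critical point other than $0$. The model is
$x_1^d + \dots + x_n^d$. Gabrielov and Kushnirenko \cite{gabrielov} proved that deformations of such a form with
constant Milnor number have constant multiplicity. If $g$ is merely equivalent to $f$, comparing Milnor numbers
gives $\nu(g) \leq d$. The problem of excluding $\nu(g) < d$ is stated in \cite{teymuri}, and as far as we know it
has remained open for $n \geq 4$.

The difficulty is that the classical topological estimates bound the multiplicity from {\it above}. Let $F$ be
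the Milnor fibre of $f$, let $h$ be its monodromy \cite{milnor}, and consider the {\bf Lefschetz numbers}
  \[ \Lambda_m(f) := \sum_{i \geq 0} (-1)^i \tr \left( h^m \mid H_i(F;\C) \right) \ . \]
The basic estimate is the following \cite{acampo1,acampo2}:
\begin{theorem}[A'Campo]\label{acampo} If $m \geq 1$ and $\Lambda_m(f) \neq 0$ then $\nu(f) \leq m$.
\end{theorem}
Our main result says that the same numbers bound the multiplicity from {\it below}. We write $J(f)$ for the ideal
generated by the partial derivatives of $f$, and $e(I)$ for the Hilbert--Samuel multiplicity of an $\m$-primary
ideal $I$.
\begin{theorem}\label{main} For every nonzero $f \in \m^2$ and every $m \geq 2$,
  \[ \left| 1 - \Lambda_m(f) \right| \ \leq \ e \left( J(f) + \m^{m-1} \right) \ \leq \ (\nu(f)-1) \, (m-1)^{n-1} \ . \]
\end{theorem}
The germ need not be reduced or have an isolated singularity. Both inequalities are equalities for
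$x_1^{\nu} + x_2^m + \dots + x_n^m$ whenever $\nu$ divides $m$. We prove Theorem \ref{main} in sections
\ref{sections} and \ref{proofmain}. In section \ref{cases} we use it to settle the problem above:
\begin{theorem}\label{ordinary} A reduced germ which is topologically equivalent to an ordinary $d$-fold point is
an ordinary $d$-fold point. In particular, ordinary points are multiplicity-rigid.
\end{theorem}
There is enough room in Theorem \ref{main} to allow a singular tangent cone as well. Here and below $\chi$ denotes
the Euler characteristic.
\begin{theorem}\label{cone} Let $n \geq 3$ and $\nu(f) = d \geq 2$. Each of the following conditions implies that
$f$ is multiplicity-rigid.
\begin{enumerate}
\item[{\rm (a)}] The germ $f$ is irreducible, $d \geq 3$, and
  $\left| 1 - \chi \left( \{ f_d = 1 \} \right) \right| > (d-2)(d-1)^{n-1}$.
\item[{\rm (b)}] The gradient of $f_d$ vanishes at only finitely many points $p \in \P^{n-1}$, and the Milnor numbers
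  $\mu_p$ of the projective tangent cone at these points satisfy
  \[ d \sum_p \mu_p < (d-1)^{n-1} \ . \]
\end{enumerate}
\end{theorem}
Condition (b) places no restriction on $f_{d+1}, f_{d+2}, \dots$, so it applies to cones with non-isolated
singularities as well as to superisolated singularities with such a tangent cone.

The proof of Theorem \ref{main} has three steps. We adapt L\^e's carousel \cite{le3} to show that only the branches
of the polar curve with polar quotient at most $m$ contribute to $\Lambda_m$. We count these branches by means of
Teissier's theory of polar invariants \cite{teissier1,teissier2}. This gives the first inequality up to a factor
$2n$, and we remove that factor with the tensor power trick.


\section{Known properties of Lefschetz numbers}\label{known}
We collect here the results from the literature on which we rely. It is convenient to work with
  \[ \tau_m(f) := 1 - \Lambda_m(f) \ . \]
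By the monodromy theorem, all eigenvalues of $h$ are roots of unity. If $f$ has an isolated critical point, the
reduced homology of $F$ is concentrated in degree $n-1$, its rank is the Milnor number $\mu(f)$, and
  \begin{equation}\label{trace} \tau_m(f) = (-1)^n \tr \left( h^m \mid \widetilde H_{n-1}(F;\C) \right) \ . \end{equation}
In this case $\mu(f)$ is the intersection multiplicity of the partial derivatives. Consequently
  \begin{equation}\label{milnor} \mu(f) \geq (\nu(f)-1)^n \ , \quad \mbox{with equality if and only if $f$ is an ordinary point.} \end{equation}
For two germs with isolated critical points, let $(f \oplus g)(x,y) := f(x) + g(y)$. Sebastiani and Thom
\cite{sebastiani} proved that the monodromy of $f \oplus g$ is the tensor product of those of $f$ and $g$. Hence
  \begin{equation}\label{st} \tau_m(f \oplus g) = \tau_m(f) \, \tau_m(g) \ . \end{equation}
In one variable, $h$ is a cyclic permutation of $\nu$ points, so that
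  \begin{equation}\label{onevar} \tau_m(x^{\nu}) = \left\{ \begin{array}{cl} 1-\nu & \mbox{ if } \nu \mid m , \\
                                                                           1     & \mbox{ otherwise.} \end{array} \right. \end{equation}
The link with Zariski's question is the topological invariance of the Milnor fibration \cite{le1}. We need it only
for irreducible germs.
\begin{theorem}[L\^e]\label{invariance} Let $f, g$ be topologically equivalent reduced germs, with $f$ irreducible.
Then $g$ is irreducible, and there is an isomorphism between the homology groups of the Milnor fibres which carries
the monodromy of $f$ to that of $g$ or to its inverse. In particular, $\Lambda_m(f) = \Lambda_m(g)$ for all $m$.
\end{theorem}
Indeed, for an irreducible germ the first homology group of the local complement of the zero set is infinite cyclic,
the Milnor fibre has the homotopy type of the corresponding cover, and $h$ generates the deck group. Passing to
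$h^{-1}$ conjugates the traces, which are integers.

A'Campo's formula \cite{acampo2} expresses $\Lambda_m(f)$ through an embedded resolution of the divisor of $f$. It
shows that $\Lambda_m$ does not change when $f$ is multiplied by a unit. We will also use its version for partial
resolutions \cite{glm}: if $Y$ is smooth and $\pi : Y \to (\C^n,0)$ is a proper modification which is an isomorphism
outside the origin, then
  \begin{equation}\label{partial} \Lambda_m(f) = \int_{\pi^{-1}(0)} \Lambda_m( f \circ \pi , q ) \ d\chi(q) \ . \end{equation}
The integrand is the Lefschetz number of the germ of $f \circ \pi$ at $q$, and the integral is taken with respect to
the Euler characteristic.

Finally, Denef and Loeser \cite{denef} identified $\Lambda_m(f)$ with the Euler characteristic of a variety of
$m$-jets of arcs. For algebraic germs their theorem contains the next statement. We include a short proof which
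applies to holomorphic germs.
\begin{lemma}\label{jet} If $f, g \in \m$ are nonzero and $f - g \in \m^{m+1}$ then $\Lambda_m(f) = \Lambda_m(g)$.
\end{lemma}
{\it Proof.} Let $K := (f) + \m^{m+1} = (g) + \m^{m+1}$. Since $K$ is $\m$-primary, we can choose $\pi$ as in
(\ref{partial}) such that $K \OO_Y$ is invertible. Let $q \in \pi^{-1}(0)$. If all elements of $K \OO_{Y,q}$ vanish to
order greater than $m$ at $q$, both local Lefschetz numbers are zero by Theorem \ref{acampo}. Otherwise no element of
$\m^{m+1}$ generates $K \OO_{Y,q}$. In a local ring, any generating set of a nonzero principal ideal contains a
generator. Hence $f \circ \pi$ and $g \circ \pi$ both generate $K \OO_{Y,q}$, and they differ by a unit. In either
case the integrands in (\ref{partial}) agree.
\hfill {} $\Box$

The Milnor fibre of a form $f_d$ is $\{ f_d = 1 \}$, and its monodromy is multiplication by $e^{2 \pi i/d}$. So
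Lemma \ref{jet} gives the familiar formula
  \begin{equation}\label{initial} \Lambda_d(f) = \chi \left( \{ f_d = 1 \} \right) \qquad \mbox{for } d = \nu(f) \ . \end{equation}


\section{Hyperplane sections}\label{sections}
Throughout this section $n \geq 2$, $m \geq 2$, and $f \in \m^2$ has an isolated critical point. We abbreviate
  \[ e_m(f) := e \left( J(f) + \m^{m-1} \right) \ . \]
Let $l$ be a general linear form and $H := \{ l = 0 \}$. We need the following result
\cite[Chap.~I, \S 2]{teissier1}.
\begin{theorem}[Teissier]\label{bertini} For general $H$, the germ $f|_H$ has an isolated critical point, and the
ideals $J(f|_H)$ and $J(f) \OO_H$ have the same integral closure.
\end{theorem}
Choose linear coordinates with $l = x_1$. The {\bf polar curve} is
  \[ \Gamma := \{ \partial_2 f = \dots = \partial_n f = 0 \} \ . \]
Let $\gamma_i$ be primitive parametrizations of its branches $\Gamma_i$, and put
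  \[ a_i := \ord \, (\partial_1 f) \circ \gamma_i \ , \qquad b_i := \ord \, l \circ \gamma_i \ , \qquad
     \rho_i := \frac{a_i + b_i}{b_i} \ . \]
By the chain rule, $(f \circ \gamma_i)' = \left( (\partial_1 f) \circ \gamma_i \right) (l \circ \gamma_i)'$. Therefore
  \begin{equation}\label{chain} \ord \, f \circ \gamma_i = a_i + b_i \qquad \mbox{and} \qquad
     \lim_{t \to 0} \ \frac{f}{l \, \partial_1 f} \left( \gamma_i(t) \right) = \frac{1}{\rho_i} \ . \end{equation}
The $\rho_i$ are the {\bf polar quotients} of $f$. The quantity which links algebra and topology is
  \[ N_m := \sum_{ i \, : \, \rho_i \leq m } (a_i + b_i) \ . \]
We begin with the algebraic side. The description of the polar branches by exceptional divisors in the next proof
goes back to \cite{teissier2}.
\begin{lemma}\label{algebra} For general $l$, the equations of $\Gamma$ define a smooth reduced curve in a punctured
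neighbourhood of $0$, and
  \[ N_m \leq 2 \, e_m(f) \ , \qquad e_m(f|_H) \leq e_m(f) \ . \]
\end{lemma}
{\it Proof.} Let $J := J(f)$ and $I := J + \m^{m-1}$. Choose a projective log resolution $\pi : Y \to (\C^n,0)$ of the
$\m$-primary ideals $J$, $\m$, $I$ which is an isomorphism outside the origin. Write
  \[ J \OO_Y = \OO_Y(-A) \ , \qquad \m \OO_Y = \OO_Y(-B) \ , \qquad I \OO_Y = \OO_Y(-C) \ , \]
and let $a_E, b_E, c_E$ be the coefficients in $A, B, C$ of a component $E$ of $\pi^{-1}(0)$. Since
$J \subset I \subset \m$,
  \begin{equation}\label{abc} b_E \ \leq \ c_E = \min \left( a_E , (m-1) b_E \right) \ \leq \ a_E \ . \end{equation}
The three line bundles are generated by global sections, so they are nef on each $E$. Put
  \[ d_E := (-A)^{n-1} \cdot E \geq 0 \ , \qquad \delta_E := (-C)^{n-1} \cdot E \geq 0 \ . \]
The multiplicity of $I$ equals $-(-C)^n$ \cite[\S 1.6.B]{lazarsfeld}. The same formula applies on the strict
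transform of a general $H$, which is linearly equivalent to $-B$. This gives
  \begin{equation}\label{mult} e(I) = \sum_E c_E \, \delta_E \ , \qquad e(I \OO_H) = \sum_E b_E \, \delta_E \ , \qquad
     e(J \OO_H) = \sum_E b_E \, d_E \ . \end{equation}
Multiplicity depends only on the integral closure, so $e_m(f|_H) = e(I \OO_H)$ by Theorem \ref{bertini}. Now
(\ref{abc}) and (\ref{mult}) show that $e_m(f|_H) \leq e_m(f)$.

The map $x \mapsto [df(x)]$ extends to a morphism $P$ from $Y$ to the projective space of linear forms, and $d_E$ is
the degree of $P|_E$. Let $[l]$ be general. Then $P^{-1}([l])$ meets $E$ in exactly $d_E$ points, these points lie on
no other component, and $P|_E$ is \'etale at each of them. So near $\pi^{-1}(0)$ the fibre $P^{-1}([l])$ is a smooth
reduced curve, transversal to the exceptional divisor. Outside that divisor it coincides with $\Gamma$, which proves
the first assertion.

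Thus each $E$ gives rise to $d_E$ branches $\Gamma_i$, and all branches arise in this way. Along such a branch $J$ is
generated by $\partial_1 f$, so $a_i = a_E$. Also $b_i \geq b_E$, because $l \in \m$. By Theorem \ref{bertini} and
(\ref{mult}),
  \[ \sum_i b_i = (\Gamma \cdot H)_0 = \mu(f|_H) = e(J \OO_H) = \sum_E b_E \, d_E \ , \]
and therefore $b_i = b_E$ for every branch. It follows from (\ref{abc}) that $\rho_i \leq m$ if and only if
$c_E = a_E$.

Suppose $c_E = a_E$. Then the effective divisor $A - C$ does not contain $E$, so its restriction to $E$ is effective,
and
  \[ \delta_E - d_E = \sum_{j=0}^{n-2} (A-C) \cdot (-C)^j \cdot (-A)^{n-2-j} \cdot E \ \geq \ 0 \ . \]
We conclude that
  \[ N_m = \sum_{ E \, : \, c_E = a_E } (a_E + b_E) \, d_E \ \leq \ 2 \sum_{ E \, : \, c_E = a_E } c_E \, \delta_E \ \leq \ 2 \, e(I) \ . \]
\hfill {} $\Box$

The topological side is a variant, for the $m$-th iterate, of L\^e's construction of a monodromy without fixed points
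\cite{le3}. The carousel was used to compute Lefschetz numbers by Tib\u ar \cite{tibar}.
\begin{lemma}\label{topology} For general $l$, \ $\left| \Lambda_m(f) - \Lambda_m(f|_H) \right| \leq N_m$.
\end{lemma}
{\it Proof.} The map $\Phi := (l,f)$ has critical locus $\Gamma$, and its zero fibre is a complete intersection with an
isolated singularity. We use the standard representative of such a map \cite{le2}, \cite[Chap.~2]{looijenga}. Let
$\mathbb B$ be a small closed ball about $0$, let $r_0 > 0$ be small compared with its radius, and let $\eta > 0$ be
small compared with $r_0$. Put
  \[ X := \left\{ x \in \mathbb B : \ |l(x)| \leq r_0 , \ |f(x)| = \eta \right\} \ . \]
Then $\Phi|_{\partial \mathbb B}$ is a submersion at all points of $X \cap \partial \mathbb B$, and $f$ makes $X$ a
bundle over the circle of radius $\eta$. This bundle is fibre homotopy equivalent to the Milnor fibration of $f$, and
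the subbundle $X' := X \cap H$ is the Milnor fibration of $f|_H$. We are free to decrease $\eta$.

Fix $\alpha > m$ such that no $\rho_i$ lies in $(m,\alpha]$, and let $r := \eta^{1/\alpha}$. On $\Gamma_i \cap X$ the
function $|l|$ has the order of magnitude $\eta^{1/\rho_i}$. For small $\eta$ we therefore have, on $\Gamma_i \cap X$,
  \begin{equation}\label{zones} 0 < |l| < r \ \mbox{ if } \rho_i \leq m \ , \qquad r < |l| < r_0 \ \mbox{ if } \rho_i > m \ . \end{equation}
Let $X^-$, $X^0$, $X^+$ be the parts of $X$ where $|l| \leq r$, $|l| = r$, $|l| \geq r$, respectively. Since $\Gamma$
avoids $X^0$, $X'$ and $\partial X$, Ehresmann's theorem shows that these are compatible subbundles of $X$, whose
fibres are compact manifolds with corners. We denote the fibres of $X, X', X^-, X^0, X^+$ by $F, F', F^-, F^0, F^+$.
The monodromy acts on their homology groups and on the exact sequences relating them. We write $\Lambda_m(X^{+})$,
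and so on, for the Lefschetz numbers of its $m$-th power.

{\it The outer part.} We claim that there is a smooth vector field $\xi$ on $X^+$, tangent to all boundary faces, with
  \begin{equation}\label{field} df(\xi) = i f \qquad \mbox{and} \qquad 0 < \im \frac{dl(\xi)}{l} < \frac{1}{m} \ . \end{equation}
All these conditions are convex, so by a partition of unity it suffices to construct $\xi$ locally. Near a point
outside $\Gamma$ the map $\Phi$ is a submersion, and we can solve
  \[ df(\xi) = i f \ , \qquad dl(\xi) = \frac{i}{\alpha} \, l \ . \]
Such a field is tangent to the level sets of $|f|$ and $|l|$, and near a point of $\partial \mathbb B$ it can be chosen
tangent to $\partial \mathbb B$. A point of $\Gamma_i \cap X^+$ lies in the interior of $X^+$, and $\partial_1 f$ does
not vanish there. Near such a point we take
  \[ \xi := \left( \frac{i f}{\partial_1 f} , 0 , \dots , 0 \right) \ . \]
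Then $df(\xi) = if$ and $dl(\xi)/l = i f / (l \, \partial_1 f)$. By (\ref{chain}) the last number is arbitrarily close
to $i/\rho_i$ when $\eta$ is small, and $\rho_i > m$ by (\ref{zones}). This proves the claim.

The flow of $\xi$ at time $2\pi$ represents the monodromy of both $X^+$ and $X^0$. By (\ref{field}), during the time
$2 \pi m$ the argument of $l$ increases along every orbit by an amount strictly between $0$ and $2\pi$. So the $m$-th
iterate has no fixed point. The Lefschetz fixed point theorem gives $\Lambda_m(X^+) = \Lambda_m(X^0) = 0$, and by the
Mayer--Vietoris sequence
  \begin{equation}\label{inner} \Lambda_m(f) = \Lambda_m(X^-) \ . \end{equation}

{\it The inner part.} The function $l$ maps the $(n-1)$-dimensional complex manifold $F$ properly to the disc of radius
$r_0$, and it is a submersion on $F \cap \partial \mathbb B$. Its critical points are the points of $\Gamma \cap F$.
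They are nondegenerate, because $\Gamma$ is smooth and reduced there and $(f \circ \gamma_i)'$ does not vanish. By
(\ref{chain}), exactly $a_i + b_i$ of them lie on $\Gamma_i$. Each critical point contributes one cell of dimension
$n-1$, its Lefschetz thimble \cite{le2}, \cite[\S 5]{lamotke}. Hence $H_*(F^-,F')$ and $H_*(F,F^-)$ are concentrated in
degree $n-1$, and by (\ref{zones})
  \[ \dim H_{n-1}(F^-,F';\C) = N_m \ . \]
Since $H_n(F,F^-) = 0$, this space injects equivariantly into $H_{n-1}(F,F';\C)$. Every eigenvalue of the monodromy on
the latter space occurs in $H_{n-1}(F;\C)$ or in $H_{n-2}(F';\C)$, so it is a root of unity. With (\ref{inner}) we
obtain
  \[ \left| \Lambda_m(f) - \Lambda_m(f|_H) \right| = \left| \tr \left( h^m \mid H_{n-1}(F^-,F';\C) \right) \right| \leq N_m \ . \]
\hfill {} $\Box$


\section{Proof of the main inequality}\label{proofmain}
We use two standard facts on multiplicities. An $\m$-primary ideal $\q$ with $n$ generators has multiplicity equal to
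its colength, and this colength is at least $e(I)$ for every $\m$-primary $I \supset \q$. Conversely, $n$ general linear
combinations of generators of $I$ generate an ideal of colength $e(I)$.

{\it Proof of Theorem} \ref{main}. Suppose first that $f$ has an isolated critical point. We show by induction on $n$
that
  \begin{equation}\label{crude} |\tau_m(f)| \leq 2n \, e_m(f) \ . \end{equation}
For $n = 1$ we have $e_m(x^\nu) = \min(\nu,m) - 1$, so (\ref{crude}) follows from (\ref{onevar}). For $n \geq 2$,
Lemmas \ref{algebra} and \ref{topology} give
  \[ |\tau_m(f)| \leq |\tau_m(f|_H)| + N_m \leq 2(n-1) \, e_m(f|_H) + 2 \, e_m(f) \leq 2n \, e_m(f) \ . \]

Now let $f^{\oplus k}$ be the sum of $k$ copies of $f$ in disjoint sets of variables. Choose an ideal
$\q \subset J(f) + \m^{m-1}$ with $n$ generators and colength $e_m(f)$. The $k$ copies of $\q$ generate an ideal with
$kn$ generators and colength $e_m(f)^k$, which is contained in the ideal defining $e_m(f^{\oplus k})$. Hence
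$e_m(f^{\oplus k}) \leq e_m(f)^k$. By (\ref{st}) and (\ref{crude}),
  \[ |\tau_m(f)|^k = \left| \tau_m \left( f^{\oplus k} \right) \right| \leq 2kn \, e_m(f)^k \ . \]
Taking $k$-th roots and letting $k \to \infty$ yields $|\tau_m(f)| \leq e_m(f)$.

For an arbitrary nonzero $f \in \m^2$, consider the polynomial
  \[ g := f_2 + \dots + f_m + x_1^{m+1} + \dots + x_n^{m+1} \ . \]
Its partial derivatives have no common zero at infinity, so its critical points are isolated. We have
$\tau_m(f) = \tau_m(g)$ by Lemma \ref{jet}, and $J(f) + \m^{m-1} = J(g) + \m^{m-1}$. This proves the first inequality
of the theorem.

For the second one, choose linear coordinates in which $f(x_1,0,\dots,0)$ has order $\nu(f)$. Then
  \[ \left( \partial_1 f , \ x_2^{m-1} , \dots , x_n^{m-1} \right) \subset J(f) + \m^{m-1} \]
is an ideal of colength $(\nu(f)-1)(m-1)^{n-1}$.
\hfill {} $\Box$

If $\nu(f) = 1$, the Milnor fibre is contractible and $\tau_m(f) = 0$. So for every nonzero $f \in \m$ and every
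$m \geq 2$ we have
  \begin{equation}\label{lower} \nu(f) \ \geq \ 1 + \frac{ |\tau_m(f)| }{ (m-1)^{n-1} } \ . \end{equation}


\section{Multiplicity-rigid germs}\label{cases}
Our first application characterizes ordinary points by an extremal property of the monodromy. It shows that, among
isolated singularities in $n$ variables, they are already recognized by their characteristic polynomial.
\begin{corollary}\label{order} Suppose $g \in \m^2$ has an isolated critical point, and all eigenvalues of its
monodromy are $d$-th roots of unity, where $d \geq 2$. Then
  \[ \mu(g) \leq (d-1)^n \ , \]
with equality if and only if $g$ is an ordinary $d$-fold point.
\end{corollary}
{\it Proof.} By (\ref{trace}) and Theorem \ref{main},
  \[ \mu(g) = |\tau_d(g)| \leq e \left( J(g) + \m^{d-1} \right) \leq e \left( \m^{d-1} \right) = (d-1)^n \ . \]
If $\mu(g) = (d-1)^n$ then $\nu(g) \geq d$ by (\ref{lower}). Now (\ref{milnor}) shows that $\nu(g) = d$ and that $g$ is
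ordinary. The converse is part of (\ref{milnor}).
\hfill {} $\Box$

{\it Proof of Theorem} \ref{ordinary}. For plane curves the statement is classical: the topological type determines
the number of branches, their multiplicities, and their intersection numbers. Let $n \geq 3$, let $f$ be an ordinary
$d$-fold point, and let $g$ be a reduced germ equivalent to $f$. The germ $f$ has an isolated singularity, so it is
irreducible.

At a point $q \neq 0$ of $g^{-1}(0)$ near the origin, $g$ is reduced and topologically equivalent to a smooth germ. By
Theorem \ref{invariance} its first Lefschetz number at $q$ is $1$, so it is smooth at $q$ by Theorem \ref{acampo}.
Thus $g$ has at most an isolated critical point, and $\mu(g) = \mu(f) = (d-1)^n$ by Theorem \ref{invariance}.

By (\ref{initial}) and (\ref{trace}), the trace of $h^d$ on $\widetilde H_{n-1}(F;\C)$ is $(d-1)^n = \mu(f)$. Hence all
eigenvalues of the monodromy of $f$ are $d$-th roots of unity. By Theorem \ref{invariance} the same holds for $g$, and
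Corollary \ref{order} applies.
\hfill {} $\Box$

{\it Proof of Theorem} \ref{cone}. (a): Let $g$ be reduced and equivalent to $f$. By Theorem \ref{invariance} and
(\ref{initial}),
  \[ |1 - \Lambda_d(g)| > (d-2)(d-1)^{n-1} \geq 1 \ . \]
In particular $\Lambda_d(g) \neq 0$, so $\nu(g) \leq d$ by Theorem \ref{acampo}. On the other hand, (\ref{lower}) gives
$\nu(g) > d-1$.

(b): If $d = 2$ then the tangent cone is smooth, and we use Theorem \ref{ordinary}. Let $d \geq 3$ and
$Z := \{ f_d = 0 \} \subset \P^{n-1}$. The hypersurface $Z$ is reduced, as its singularities are isolated. It is also
irreducible. For $n \geq 4$, two components would meet in a set of positive dimension. For $n = 3$, a splitting into
curves of degrees $d_1, d_2$ would give $\sum_p \mu_p \geq d_1 d_2 \geq d-1$ by B\'ezout's theorem, because the Milnor
number of a union of two curve germs is at least their intersection number. This contradicts the hypothesis. So $f_d$
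is irreducible, and hence so is $f$.

The Euler characteristic of $Z$ exceeds that of a smooth hypersurface of degree $d$ by $(-1)^{n-1} \sum_p \mu_p$
\cite[Chap.~5, \S 4]{dimca}. Since $\{ f_d = 1 \}$ is a $d$-fold cover of $\P^{n-1} \setminus Z$, we get
  \[ 1 - \chi \left( \{ f_d = 1 \} \right) = (-1)^n \Big( (d-1)^n - d \sum_p \mu_p \Big) \ . \]
The bracket is greater than $(d-1)^n - (d-1)^{n-1} = (d-2)(d-1)^{n-1}$, so (a) applies.
\hfill {} $\Box$

For surfaces in $\C^3$, the inequality in (b) reads $\sum_p \mu_p \leq d-2$. It becomes less restrictive as the
dimension grows:
\begin{corollary} For every $d \geq 3$ there is an $n_0$ with the following property. If $n \geq n_0$, $\nu(f) = d$, and
the projective tangent cone of $f$ has only simple {\rm (}$ADE${\rm )} singularities, then $f$ is multiplicity-rigid.
\end{corollary}
{\it Proof.} Let $s := n-1$, and normalize the spectrum of a singularity in $s$ variables to lie in $(0,s)$. All spectral
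numbers of a simple singularity belong to the open interval of length $1$ centred at $s/2$. By Varchenko's theorem
\cite{varchenko}, the singular points of a hypersurface of degree $d$ in $\P^s$ with isolated singularities together
have at most as many spectral numbers in this interval as $x_1^d + \dots + x_s^d$. That is,
  \[ \sum_p \mu_p \ \leq \ \# \left\{ k \in \{ 1, \dots, d-1 \}^s : \ \left| k_1 + \dots + k_s - \frac{sd}{2} \right| < \frac{d}{2} \right\} \ . \]
By the central limit theorem, the right-hand side is $o \left( (d-1)^s \right)$ as $s \to \infty$. So Theorem
\ref{cone}(b) applies for large $n$.
\hfill {} $\Box$

So far we have used the same iterate for the upper and the lower bound. Two different iterates give examples whose
tangent cone is a multiple hyperplane.
\begin{corollary}\label{cover} Let $n \geq 3$, let $\varphi(x_2,\dots,x_n)$ be an ordinary $d$-fold point, and let
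$a \geq 2$ be a divisor of $d$. Then $f = x_1^a + \varphi$ is multiplicity-rigid.
\end{corollary}
{\it Proof.} By Theorem \ref{ordinary} we may assume $a < d$. The germ $f$ has an isolated singularity, so it is
irreducible. By Theorem \ref{acampo} and (\ref{initial}), $\tau_a(\varphi) = 1$ and $|\tau_d(\varphi)| = (d-1)^{n-1}$.
Hence (\ref{st}) and (\ref{onevar}) give
  \[ \Lambda_a(f) = a \ , \qquad |\tau_d(f)| = (a-1)(d-1)^{n-1} \ . \]
An equivalent germ $g$ has the same Lefschetz numbers. Thus $\nu(g) \leq a$ by Theorem \ref{acampo}, and $\nu(g) \geq a$
by (\ref{lower}).
\hfill {} $\Box$

These results extend to reducible germs. A homeomorphism between analytic germs matches their irreducible components
\cite[Lemma A.8]{gau}, and multiplicities add. So a reduced germ is multiplicity-rigid whenever all of its irreducible
factors are. For example, this holds for the cone over any finite union of smooth projective hypersurfaces, however
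they intersect.


\section{Closing remarks}
We end with three questions. First, how far can the threshold in Theorem \ref{cone}(a) be lowered? The condition
$\chi(\{ f_d = 1 \}) \neq 0$, which suffices for $\nu(g) \leq d$, is not enough if the examples of \cite{openai1} are
correct. That preprint gives topologically right equivalent germs $f, g$ with isolated singularities and
multiplicities three and two. The same is then true of $f \oplus z^3$ and $g \oplus z^3$, while
$\Lambda_3(f \oplus z^3) = 1 + 2 \tau_3(f)$ is odd. Second, is every Brieskorn--Pham polynomial
$x_1^{a_1} + \dots + x_n^{a_n}$ multiplicity-rigid? Corollary \ref{cover} covers only the exponents $(a,d,\dots,d)$ with
$a \mid d$. Finally, the tensor power trick hides the cancellations behind the inequality
$|\tau_m(f)| \leq e(J(f) + \m^{m-1})$. Can $\tau_m(f)$ be realized, up to sign, as the trace of a natural quasi-unipotent
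operator on a space of exactly this dimension?


\end{document}
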